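\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Best contractions of surfaces with boundary]{On best Lipschitz maps between hyperbolic surfaces with boundary in the contracting case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Thurston's theory of minimal stretch maps to pairs of hyperbolic structures on a surface with boundary whose best Lipschitz constant is less than one. We prove that the stretch locus is then a finite geodesic graph of bounded complexity, on which every optimal map is a similarity. This establishes, for such pairs and in a stronger form, the gramination conjecture of Gu\'eritaud and Kassel. We also express the best Lipschitz constant as a maximal ratio of lengths of weighted graphs, and we construct the analogues of stretch lines.

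\bigskip
\noindent AMS Mathematics Subject Classification: 32G15; 30F60; 57K20.

\medskip
\noindent Keywords: Teichm\"uller space, surface with boundary, Thurston's asymmetric metric, stretch locus, geodesic graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $S$ denotes a compact connected oriented surface with nonempty boundary and $\chi(S)<0$, and $\T(S)$ denotes the reduced Teichm\"uller space of marked hyperbolic structures on $S$ with geodesic boundary. We attach a funnel to each boundary component of $X\in\T(S)$, and we use the same letter for the resulting complete surface. All maps between marked surfaces are assumed to be homotopic to the identity of $S$.

We write $l_X(\gamma)$ for the geodesic length of a closed curve $\gamma$, and we set
\[
K(X,Y)=\sup_{\gamma\ \mathrm{simple}}\frac{l_Y(\gamma)}{l_X(\gamma)},\qquad
L(X,Y)=\inf_{f:X\to Y}\Lip(f).
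\]
Since funnels retract onto their boundaries, $L(X,Y)$ is also the best constant for maps between the compact surfaces, with no condition on the boundary. A map attaining the infimum is called \emph{optimal}. Its \emph{stretch locus} is the set of points where its local Lipschitz constant equals $L(X,Y)$. We let $E(X,Y)\subset X$ be the intersection of the stretch loci of all optimal maps.

A \emph{network} $N$ is a finite graph $G$, together with weights $w_e\ge0$ on its edges and a homotopy class of maps $G\to S$. It is \emph{embedded} if this class contains an embedding. A \emph{realization} of $N$ in $X$ is a map $h$ in this class whose edges are geodesic segments, possibly constant. We denote their lengths by $|h_e|$, and we set
\[
l_X(N)=\min_h\sum_e w_e|h_e|.
\]
The \emph{faces} of a graph embedded in a surface are the components of its complement. The boundary of a face consists of edge paths, which we call \emph{walks}.

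We shall use three classical facts.
\begin{enumerate}[(F1)]
\item Along a unit speed geodesic of $\HH$, the hyperbolic sine $u$ of the signed distance to a line satisfies $u''=u$.
\item (Cauchy's arm lemma.) If two convex polygons of $\HH$ have the same side lengths, and each angle of the first is at least the corresponding angle of the second, then they are congruent.
\item (Reshetnyak \cite{Re}.) For every closed geodesic polygon $P$ in a CAT$(-1)$ space there are a convex polygon $P''\subset\HH$ with the same side lengths, and a $1$-Lipschitz map defined on the region bounded by $P''$ that sends $P''$ onto $P$ by arc length.
\end{enumerate}
Convex polygons are allowed to be \emph{flat}, that is, to run once back and forth along a segment.

For closed surfaces, Thurston \cite{Th} proved that $L=K\ge1$, that optimal maps stretch a geodesic lamination by the factor $L$, and that any two structures are joined by a concatenation of stretch segments. Liu, Papadopoulos, Su and Th\'eret \cite[\S3.1]{LPST} pointed out that $K$ can be less than $1$ when there is a boundary. This happens on every such surface, see \cite{Pa,PT}, and the deformations that shorten all curves were parametrized by Danciger, Gu\'eritaud and Kassel \cite{DGK}. The authors of \cite{LPST} restored positivity by adding arcs to the definition of $K$. Alessandrini and Disarlo \cite{AD} extended Thurston's theory to the resulting arc metric, which corresponds to maps preserving the boundary.

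For the function $L$ itself, the following is a special case of the work of Gu\'eritaud and Kassel.

\begin{theorem}[{\cite[Theorem 1.3 and Corollary 1.12]{GK}}]\label{th:GK}
For $X,Y\in\T(S)$, the set $E(X,Y)$ is nonempty and is the stretch locus of some optimal map. If $L(X,Y)>1$, it is a compact geodesic lamination, and $L(X,Y)$ is the supremum of the length ratios of closed curves.
\end{theorem}

When $L<1$, closed curves no longer compute $L$ \cite[\S10]{GK}, and the structure of $E$ was left open. Gu\'eritaud and Kassel conjectured \cite[Conjecture 1.4]{GK} that $E$ is then a \emph{gramination}: the union of a finite set $F$ and of a lamination of $X\smallsetminus F$ with finitely many leaves ending on $F$. Our goal is to prove, in this range, the counterparts of Thurston's three results.

\begin{theorem}\label{th:A}
Let $X,Y\in\T(S)$ satisfy $L=L(X,Y)<1$. Then $E(X,Y)$ is a finite graph with geodesic edges. Each of its faces is locally convex and contains a funnel. Apart from components that are simple closed geodesics, it has at most $3|\chi(S)|$ edges. Every optimal map embeds $E(X,Y)$ in $Y$, multiplies the lengths of its edges by $L$, and preserves its oriented angles.
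\end{theorem}

\begin{theorem}\label{th:B}
If $L(X,Y)<1$, then
\[
L(X,Y)=\max_N\frac{l_Y(N)}{l_X(N)},
\]
where $N$ ranges over the embedded networks with $l_X(N)>0$. The maximum is attained by a connected network with at most $3|\chi(S)|$ edges, supported in $E(X,Y)$.
\end{theorem}

In \S\ref{s:lines} we define \emph{contraction lines}. They are obtained by scaling the edges of a spine while keeping its angles.

\begin{theorem}\label{th:C}
If $L=L(X,Y)<1$, there is a path $(Z_s)_{L\le s\le1}$ in $\T(S)$ with $Z_L=Y$ such that
\[
L(X,Z_s)=s,\qquad L(Z_s,Z_{s'})=s'/s\quad\text{for } s'\le s.
\]
It is a concatenation of segments of contraction lines, whose number is bounded in terms of $S$, and the constants $s'/s$ are attained by homeomorphisms. If $E(X,Y)$ is a spine of $X$, then $Z_1=X$.
\end{theorem}

The conjecture in \cite{GK} is stated for a geometrically finite Fuchsian group and an arbitrary second representation. Theorem \ref{th:A} proves it in the setting of Teichm\"uller theory, and shows that no infinite leaf occurs there. We do not settle it for other representations.

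The method follows Thurston's suggestion \cite{Th} that minimal stretch maps should be governed by a max flow--min cut principle. Daskalopoulos and Uhlenbeck \cite{DU} developed this idea by analytic means, and D.~Thurston \cite{DT} established dualities of this kind for maps between graphs. We also adapt an argument of Tutte \cite{Tu}, whose theorem was extended to nonpositively curved surfaces by Colin de Verdi\`ere \cite{CdV}. For a different extremal problem on weighted graphs in hyperbolic surfaces, see Lam \cite{Lam}. The main new point is that an extremal network has no disk face, which bounds its complexity.

\section{Networks and the best Lipschitz constant}

We shall need to perturb the metric of $X$. A metric $m$ on $X$ is \emph{admissible} if it is complete, negatively curved, and a constant multiple of the hyperbolic metric outside a compact set. A \emph{core} for $m$ is a closed $r$-neighborhood of the convex core of $X$ whose interior contains this compact set. A core is $m$-convex, and the nearest point retraction onto it is $1$-Lipschitz. Hence optimal maps and minimizing realizations exist, and we always take the latter inside a core. Over a core, the lifts of maps $X\to Y$ to the universal covers are quasi-isometries at bounded distance from each other. We define $L(m,Y)$ and $l_m(N)$ as before.

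\subsection{The Lipschitz constant is a supremum over networks}

Two realizations of a network can be interpolated by moving the vertices along geodesics, and the edge lengths are then convex functions. Consequently a realization without constant edges is minimizing if and only if
\begin{equation}\label{eq:balance}
\sum w_eu_e=0\quad\text{at every vertex},
\end{equation}
where the $u_e$ are the unit vectors of the edges issuing from the vertex.

\begin{lemma}\label{l:minimax}
Fix a finite graph $G$, a homotopy class of maps $G\to S$, and numbers $a_e>0$. Let $\lambda$ be the minimum of $\max_e|y_e|/a_e$ over the realizations $y$ in $Y$. Then there are weights $w_e\geq0$, not all zero, with $l_Y(G,w)\ge\lambda\sum w_ea_e$.
\end{lemma}

\begin{proof}
The set of vectors $(t_e)$ such that $t_e\ge|y_e|$ for some $y$ and all $e$ is convex. It is disjoint from the open orthant $\{t_e<\lambda a_e\}$. Take for $w$ a separating linear form.
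\end{proof}

\begin{proposition}\label{p:dual}
For every admissible metric $m$, the constant $L(m,Y)$ is the supremum of $l_Y(N)/l_m(N)$ over the embedded networks with $l_m(N)>0$.
\end{proposition}

\begin{proof}
Clearly $l_Y(N)\le L(m,Y)\,l_m(N)$ for every network. Choose an increasing sequence of finite sets $V_k$ whose union is dense in a core. Let $G_k$ have vertex set $V_k$, and one edge for each nonconstant geodesic segment of length $a_e\le k$ with endpoints in $V_k$. Let $\lambda_k$ be given by Lemma \ref{l:minimax}.

A realization attaining $\lambda_k$ defines an equivariant map from the preimage of $V_k$ to $\HH$, which is $\lambda_k$-Lipschitz on pairs of points at distance at most $k$. The holonomy of $Y$ is nonelementary, so a subsequence of these maps converges. The limit extends to the core by density, and to $X$ by retraction. Hence $\liminf\lambda_k\ge L(m,Y)$.

The image of $G_k$ in $X$ is an embedded finite graph. Give each of its edges the sum of the weights of the edges of $G_k$ that cover it. The resulting network has $l_m\le\sum w_ea_e$. Each of its realizations in $Y$ induces a piecewise geodesic map of $G_k$ with the same weighted length, so it has $l_Y\ge\lambda_k\sum w_ea_e$.
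\end{proof}

\subsection{Balanced graphs have convex faces}

A finite set of unit vectors in a plane is \emph{balanced} if it is not contained in an open half-plane. Equivalently, some nontrivial nonnegative combination of these vectors vanishes. The next lemma is a version of Tutte's argument. It is here that we use the fact that $Y$ is a hyperbolic structure on the surface in which the graph is embedded.

\begin{lemma}\label{l:tutte}
Let $G$ be a finite graph embedded in $Y$. Let $y$ be a realization of it without constant edges, whose edge directions are balanced at each vertex. Lift it to $y:\widetilde G\to\HH$.
\begin{enumerate}[(a)]
\item A vertex whose image lies in an open half-plane is the origin of an infinite injective edge path whose image stays in this half-plane.
\item The image of each walk of $\widetilde G$ is a convex curve. In particular, the boundary of a disk face of $G$ is mapped to a convex polygon, possibly flat.
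\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u$ be the function of (F1) for the boundary line, positive at the given vertex. By the balance condition, $u$ has nonnegative initial derivative along some edge. By (F1), it increases strictly along this edge. Repeat at the other endpoint.

(b) Suppose that a walk has four vertices $p_1,q_1,p_2,q_2$, in this order, such that a line strictly separates the images of the $p_i$ from those of the $q_i$. The limit set of $Y$ is a Cantor set, so we may assume that it does not contain the endpoints of the line.

Join $p_1$ to $p_2$, and $q_1$ to $q_2$, by arcs running inside the face along the walk and crossing exactly once. Prolong them by the paths given by (a). Those issuing from the $p_i$ are disjoint from those issuing from the $q_i$. Since $y$ is at bounded distance from the inclusion, the ends of the two prolonged curves lie in two disjoint arcs of $\partial\HH$. Closing up the curves along these arcs, we get two closed curves in a disk that cross exactly once. This is impossible.

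Thus no line is crossed alternately by four vertices of the walk. If the image had vertices strictly on both sides of the line carrying one of its edges, we could tilt this line about the midpoint of the edge, in one direction or the other, and obtain four such vertices. So the image lies on the boundary of its convex hull. As it meets a generic line at most twice, it runs along this boundary monotonically.
\end{proof}

Angles between two geodesic segments are taken in $[0,\pi]$.

\begin{lemma}\label{l:polygon}
Let $P$ be a closed geodesic polygon in a complete simply connected surface of curvature at most $-a^2<-1$. Let $P'\subset\HH$ be a convex polygon with the same nonzero side lengths. If each angle of $P$ is at least the corresponding angle of $P'$, then $P$ and $P'$ are both flat, with the same angles.
\end{lemma}

\begin{proof}
Let $P''$ be given by (F3). Its angles are at least those of $P$, hence at least those of $P'$. By (F2), the three polygons have the same angles. Suppose that one of them lies in $(0,\pi)$. As the curvature is less than $-1$, the two neighboring vertices are strictly farther apart in $P$ than in $P''$. This contradicts (F3).
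\end{proof}

\subsection{Taut lines are closed}

We say that an admissible metric $m$ is \emph{normalized} if $L(m,Y)=1$ and its curvature is at most $-a^2$ for some $a>1$. If $L(X,Y)<1$, the metric of $X$ becomes normalized, with $a=1/L(X,Y)$, once all lengths are multiplied by $L(X,Y)$.

A geodesic segment, ray or line is \emph{taut} for an optimal map $f$ if, in the universal covers, $f$ is isometric on it. A closed geodesic with $l_Y=l_m$ is taut for every optimal map. We let $K^*$ be the supremum of $l_Y/l_m$ over all closed curves.

\begin{lemma}\label{l:lines}
Let $m$ be normalized and let $f$ be optimal. We consider geodesics lying over a fixed core.
\begin{enumerate}[(a)]
\item The taut lines are the lifts of finitely many closed geodesics, each satisfying $l_Y=l_m$.
\item Every taut ray $r$ is asymptotic to a taut line $A$, and $f(r)\subset f(A)$.
\item If $K^*=1$, there is a taut line.
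\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $D$ such that $d(f(p),f(q))\le1$ implies $d(p,q)\le D$ over the core. Let $A,A'$ be taut lines, and suppose that $A(t)$ is within $D$ of $A'$ for $|t|\le T$. By the curvature bound, $d(A(t),A')=O(e^{-aT})$ for $|t|\le1$.

By (F1), the hyperbolic sine of $d(f(A(t)),f(A'))$ has the form $|\alpha e^t+\beta e^{-t}|$. As $f$ is $1$-Lipschitz, $\alpha$ and $\beta$ are $O(e^{-aT})$. Since $a>1$, there is a uniform $T_0$ such that, if $T\geq T_0$, this distance is at most $1$ for $|t|\le T+1$. Then $A(t)$ is within $D$ of $A'$ for $|t|\le T+1$. By induction this holds for all $t$, so $A=A'$.

The vectors tangent to taut lines form a compact invariant set for the geodesic flow of $(X,m)$. We have just shown that sufficiently close vectors in this set lie on a common short orbit segment. It is therefore a finite union of closed orbits.

(b) The limit set of $r$ under the flow is connected and consists of taut lines. So $r$ is asymptotic to a taut line $A$, and $d(r(t),A)=O(e^{-at})$. The function $\alpha e^t+\beta e^{-t}$ associated with $f(r)$ and $f(A)$ is then $O(e^{-at})$ as $t\to+\infty$, so it vanishes.

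(c) Let $\gamma$ be a lifted closed geodesic and let $T>0$. By the triangle inequality, the mean over a period of $d(f(\gamma(t)),f(\gamma(t+T)))$ is at least $T\,l_Y(\gamma)/l_m(\gamma)$. Hence there are arbitrarily long segments on which $f$ is arbitrarily close to being isometric. Take a limit.
\end{proof}

\subsection{The supremum is attained on a network of bounded size}

\begin{proposition}\label{p:bounded}
Let $m$ be normalized. There is a connected network $N$ with positive weights and at most $3|\chi(S)|$ edges such that $l_Y(N)=l_m(N)$, and $N$ has a minimizing realization in $(X,m)$ without constant edges.
\end{proposition}

\begin{proof}
If $K^*=1$, take a closed geodesic given by Lemma \ref{l:lines}. Assume now that $K^*<1$. Let $R=R_F$ be the supremum of $l_Y/l_m$ over the embedded networks whose first Betti number is at most $F$. By Proposition \ref{p:dual}, $R_F\to1$. We fix $F$ so large that $R>K^*$.

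\smallskip
\noindent\textbf{Step 1. The supremum $R$ is attained.}
The ratio $l_Y/l_m$ does not decrease if we keep only the best component, or if we delete an edge with a free end. We may also erase a bivalent vertex, giving the merged edge the smaller of the two weights. So there is a maximizing sequence $N_n$ with a fixed underlying graph. Normalize it by $l_m(N_n)=1$, and let $h_n$ be minimizing realizations.

After extraction, the vertices converge, and each edge is \emph{short} (its length tends to $0$), \emph{medium} (it converges to a nonconstant segment) or \emph{long} (its length tends to $\infty$). The weights of the medium edges converge, and those of the long edges tend to $0$. Let $\mu\le1$ be the limit of the weighted length of the medium edges. Delete the long edges, contract a maximal forest of short edges, and delete the remaining short edges, which are now trivial loops. We obtain an embedded network $N_\infty$ with $l_m(N_\infty)\le\mu$.

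For fixed base points $o,o'$ and all $\gamma\in\pi_1(S)$ we have
\[
d_Y(o',\gamma o')\le K^*d_m(o,\gamma o)+O(1).
\]
Indeed, $\gamma$ becomes cyclically reduced after multiplication by at most one generator, and for cyclically reduced words displacement and translation length differ by a bounded amount.

Realize $N_n$ in $Y$ by adding the long edges to a minimizing realization of $N_\infty$. In the limit we get
\[
R\le l_Y(N_\infty)+K^*(1-\mu)\le R\mu+K^*(1-\mu).
\]
So $\mu=1$, and $N_\infty$ attains $R$.

\smallskip
\noindent\textbf{Step 2. Lengths and angles.}
Let $N=(G,w)$ attain $R$ with the least number of edges, and let $h$ be a minimizing realization in $(X,m)$. Then $G$ is connected and its weights are positive. It is not a circle, because $R>K^*$, so its vertices have valence at least $3$. No edge of $h$ is constant, since such an edge could be contracted or deleted.

Apply Lemma \ref{l:minimax} with $a_e=|h_e|$. The definition of $R$ gives $\lambda\le R$, so there is a realization $y$ in $Y$ with $|y_e|\le R|h_e|$ for all $e$. Since $l_Y(N)=R\sum w_e|h_e|$, the realization $y$ is minimizing and
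\begin{equation}\label{eq:similar}
|y_e|=R|h_e|\quad\text{for all }e.
\end{equation}

Consider two half-edges that are consecutive at a vertex for the embedding of $G$. Let $w_1,w_2$ be their weights, $u_1,u_2$ their directions under $h$, and $u_1',u_2'$ their directions under $y$. Split the vertex so as to separate these two half-edges from the others, and give the new edge the weight
\[
w_0=|w_1u_1'+w_2u_2'|.
\]
The new network is embedded and has the same Betti number. Let $h$ and $y$ be constant on the new edge.

By \eqref{eq:balance}, moving the two new vertices in $Y$ with velocities $\xi_1,\xi_2$ changes the weighted length at the rate
\[
w_0|\xi_1-\xi_2|-\langle w_1u_1'+w_2u_2',\xi_1-\xi_2\rangle\ge0.
\]
By convexity, $y$ is still minimizing. By the maximality of $R$, so is $h$. The same computation in $(X,m)$ then gives $|w_1u_1+w_2u_2|\le w_0$. In other words, \emph{the angle between consecutive edges under $h$ is at least their angle under $y$.}

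\smallskip
\noindent\textbf{Step 3. There is no disk face.}
Suppose that $G$ has a disk face. By Lemma \ref{l:tutte}, $y$ maps its boundary to a convex polygon. The metric $R^2m$ has curvature at most $-a^2$. By \eqref{eq:similar}, Step 2 and Lemma \ref{l:polygon}, the boundary is the union of two edge paths $c_1,c_2$ with the same endpoints, which $h$ maps onto a single geodesic segment, and so does $y$.

Add $t$ to the weights along $c_1$ and subtract $t$ along $c_2$, with multiplicities. This preserves \eqref{eq:balance} and the weighted length, both for $h$ and for $y$. So the network attains $R$ as long as its weights are nonnegative. Some edge occurs exactly once in the boundary of the face, for otherwise the closure of the face would be a closed surface. The weight of this edge varies with $t$. Hence we can make some weight vanish, which contradicts the minimality of the number of edges.

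All faces therefore have nonpositive Euler characteristic, so $\chi(G)\ge\chi(S)$. It follows that $G$ has at most $3|\chi(S)|$ edges and Betti number at most $1-\chi(S)$. Thus $R_F$ is independent of $F$ for large $F$, and $R=1$.
\end{proof}

\section{The stretch locus}

In this section $L=L(X,Y)<1$, and $m$ is the normalized multiple of the metric of $X$. Optimal maps are then $1$-Lipschitz.

\subsection{Tight graphs}

\begin{definition}
A geodesic segment is \emph{rigid} if it is taut for every optimal map. A finite union $G$ of nonconstant rigid segments is a \emph{tight graph} if, at each point of $G$, the images under an optimal map of the edges issuing from this point have balanced directions.
\end{definition}

The condition does not depend on the optimal map. Indeed, let $f,f'$ be optimal. Their geodesic midpoint is optimal too. By the equality case in the convexity of the distance in $\HH$, on a rigid segment $f'$ differs from $f$ by a translation along the image line. So at a given point, either $f$ and $f'$ agree on all rigid segments issuing from it, or they map all of them into one line with the same directions.

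A finite union of tight graphs is tight. A tight graph has no free end. It is straight at its bivalent vertices, since a $1$-Lipschitz map cannot increase the angle between taut segments. We erase these vertices.

\begin{lemma}\label{l:tight}
A tight graph has no disk face. The length of a strictly increasing chain of tight graphs is bounded in terms of $S$. In particular there is a largest tight graph $G_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:tutte}, an optimal map sends the boundary of a disk face to a convex polygon, with the same side lengths and no larger angles. By Lemma \ref{l:polygon}, this boundary is flat. This is impossible for an embedded geodesic graph without free ends.

Hence $\chi(S)\le\chi(G)\le0$ for every tight graph $G$. If $G\subsetneq G'$ are tight, then either $\chi(G')<\chi(G)$, or $G'$ is the disjoint union of $G$ and of some simple closed geodesics. The number of disjoint simple closed geodesics is bounded.
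\end{proof}

Let $N$ be a network with positive weights such that $l_Y(N)=l_m(N)$, and let $h$ be a minimizing realization without constant edges. For every optimal $f$, the weighted length of $f\circ h$ is at most $l_m(N)=l_Y(N)$. So $f$ is isometric on the edges and $f\circ h$ is minimizing. By \eqref{eq:balance}, \emph{the image of $h$ is a tight graph.} In particular, $G_0$ contains every closed geodesic with $l_Y=l_m$.

\subsection{The stretch locus is the largest tight graph}

\begin{proposition}\label{p:main}
We have $E(X,Y)=G_0$.
\end{proposition}

\begin{proof}
Rigid segments lie in $E(X,Y)$, so $G_0\subset E(X,Y)$. Suppose that $x\in E(X,Y)\smallsetminus G_0$. Choose a closed disk $\Delta$ around $x$ disjoint from $G_0$, and a smooth function $\varphi\ge0$ supported in $\Delta$ with $\varphi(x)>0$. We shall construct a tight graph that meets $\Delta$, which is a contradiction.

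\smallskip
\noindent\textbf{Step 1. Perturbation.}
Let $L_n=L(e^{-2\varphi/n}m,Y)$. If $L_n\le1$, there would be an optimal map for $m$ whose local Lipschitz constant at $x$ is less than $1$. So $L_n>1$. Clearly $L_n\to1$. For large $n$, the metrics $m_n=L_n^2e^{-2\varphi/n}m$ are normalized, and they have a common core.

Let $N_n$ be the network given by Proposition \ref{p:bounded} for $m_n$. Let $h_n$ be its minimizing realization, and let $f_n$ be an optimal map for $m_n$. As above, the edges of $h_n$ are taut for $f_n$, and $f_n\circ h_n$ satisfies \eqref{eq:balance}.

We pass to a subsequence with the following properties. The underlying graph is fixed, and its vertices converge. Each edge is short, medium or long, and it meets $\Delta$ either for all $n$ or for none. The ratios of the weights converge in $[0,\infty]$. The maps $f_n$ converge to an optimal map $f_\infty$ for $m$. The images of the $h_n$ converge in the Hausdorff topology; we let $\Lambda$ be the preimage of their limit in the universal cover.

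\smallskip
\noindent\textbf{Step 2. Clusters.}
A \emph{cluster} is a component of the subgraph formed by all the vertices and the short edges. For large $n$ it lifts to the universal cover, where it shrinks to a point $v$. At least one medium or long half-edge leaves it. Collapsing the cluster to a point cannot decrease the weighted length of $h_n$. Hence
\begin{equation}\label{eq:cluster}
\sum_{e\text{ in the cluster}}w_e|(h_n)_e|=o(1)\max_{e\text{ leaving it}}w_e.
\end{equation}

Take the scalar product of the equations \eqref{eq:balance} for $f_n\circ h_n$ with a Killing field of $\HH$, and sum over the vertices of the cluster. The short edges cancel out, because the component of a Killing field along a geodesic is constant. Divide by the largest weight of a leaving half-edge and let $n\to\infty$. We obtain:
\begin{itemize}
\item[($*$)] the leaving half-edges whose weights are comparable to the largest one converge to segments or rays issuing from $v$, which are taut for $f_\infty$ and whose images have balanced directions.
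\end{itemize}
Every point of $\Lambda$ is a limit of vertices or is interior to a limit of edges. So from every point of $\Lambda$ there issue segments of $\Lambda$, taut for $f_\infty$, whose images have balanced directions.

\smallskip
\noindent\textbf{Step 3. Every limit of lifts of long edges lies over $G_0$.}
Such a limit is a ray or a line, taut for $f_\infty$. By Lemma \ref{l:lines}, it is asymptotic to a taut line $A$, which lies over $G_0$. Suppose that it is not contained in $A$. Extend it to a maximal taut ray or line $r\subset\Lambda$. By Lemma \ref{l:lines}(a), $r$ is not a line, so it has an origin $v\notin A$. By Lemma \ref{l:lines}(b), $f_\infty(r)\subset f_\infty(A)$.

Let $P$ be the side of $A$ containing $v$. Let $P'$ be the closed half-plane bounded by $f_\infty(A)$ that corresponds to $P$ under the marking. No taut segment of $\Lambda$ issuing from $v$ is mapped in the direction opposite to $f_\infty(r)$, since it would extend $r$. By the balance condition at $v$, one of these segments is mapped to a segment that leaves $P'$. So the function
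\[
\psi(z)=d(f_\infty(z),P'),\qquad z\in\Lambda\cap P,
\]
takes positive values.

Over the core, $f_\infty$ is a quasi-isometry at bounded distance from the lift of a homeomorphism. Hence $\psi$ is bounded, and it is positive only within bounded distance of $A$. It is also invariant under the stabilizer of $A$, and it vanishes on $A$. It therefore attains a positive maximum at a point outside $A$. By the balance condition at this point and (F1), $\psi$ increases strictly along some segment of $\Lambda$ issuing from it. This is absurd.

\smallskip
\noindent\textbf{Step 4. Heavy edges.}
Let $f$ be any optimal map for $m$. Let $\ell_e$ be the $m$-length of the edge $e$ of $h_n$, and let $\ell_e'\le\ell_e$ be the distance between the images under $f$ of the endpoints of a lift of this edge. We have $\sum w_e\ell'_e\ge l_Y(N_n)=l_{m_n}(N_n)$. Since $L_n>1$, this gives
\begin{equation}\label{eq:deficit}
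0\le\sum_ew_e(\ell_e-\ell'_e)\le\sum_e w_e\ell_e-l_{m_n}(N_n)
<\frac{\max\varphi}{n}\sum_{e\text{ meeting }\Delta}w_e\ell_e .
\end{equation}
In particular some edge meets $\Delta$. By Step 3, no long edge meets $\Delta$, and no long edge leaves a cluster converging to a point of $\Delta$. So there are medium edges whose limit meets $\Delta$. Let $W_n$ be the largest of their weights. By \eqref{eq:cluster}, the right-hand side of \eqref{eq:deficit} is $O(W_n/n)$.

Call a medium edge \emph{heavy} if $w_e/W_n$ does not tend to $0$. For a heavy edge, \eqref{eq:deficit} gives $\ell_e-\ell_e'\to0$. As $f$ was arbitrary, the limit of a heavy edge is rigid.

Let $G_1$ be the union of $G_0$ and of the limits of the heavy edges. The balance condition is clear at the points of $G_0$ and at the interior points of these limits. Let $v\notin G_0$ be an endpoint of the limit of a heavy edge. By Step 3, all the edges leaving the corresponding cluster are medium. Those of largest order of weight are heavy, and ($*$) gives the balance condition at $v$. So $G_1$ is tight, and it meets $\Delta$.
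\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
The image of the realization in Proposition \ref{p:bounded} is a connected tight graph. It lies in $E(X,Y)$, and it has at most $3|\chi(S)|$ edges by Lemma \ref{l:tight}. Give it weights as in the proof of Proposition \ref{p:dual}, and erase its bivalent vertices. This embedded network has $l_Y=l_m$.
\end{proof}

\subsection{Optimal maps embed the stretch locus}

\begin{proof}[Proof of Theorem \ref{th:A}]
By Proposition \ref{p:main} and Lemma \ref{l:tight}, $E=E(X,Y)$ is a finite geodesic graph with rigid edges and without disk faces. This gives the bound on the number of edges. Let $f$ be optimal.

\emph{Angles.} At a vertex, the angles between the images of consecutive edges add up to at least $2\pi$, since these directions are balanced. Each of them is at most the angle of the corresponding corner in $X$, and the latter angles add up to $2\pi$. So all corners have angle at most $\pi$, and $f$ preserves these angles.

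\emph{Each component is embedded.} Let $\widetilde G$ be a component of the preimage of $E$ that is not a line. It is a tree, whose stabilizer is the fundamental group of an essential subsurface. Let $C\subset\HH$ be the convex hull of the limit set of this group, acting through the holonomy of $Y$. By Lemma \ref{l:tutte}(a), $f(\widetilde G)\subset C$.

Each walk $c$ of $\widetilde G$ has the same stabilizer as a boundary line $A_c$ of $C$. By Lemma \ref{l:tutte}(b), $f(c)$ is a periodic convex curve. So either $c$ is straight and $f(c)=A_c$, or $f(c)$ is disjoint from $A_c$. In both cases, $f(c)$ bounds a convex region $R_c$ containing the half-plane beyond $A_c$. As the markings preserve orientation, $R_c$ lies on the same side of $f(c)$ as the face does of $c$.

Glue the regions $R_c$ abstractly along $\widetilde G$. The angles at each vertex add up to $2\pi$, so we obtain a complete hyperbolic surface with a local isometry to $\HH$. This map is an isometry. Hence $f$ embeds $\widetilde G$ and preserves oriented angles.

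\emph{Distinct components have disjoint images.} The ends of two distinct components of the preimage of $E$ are unlinked. So their convex hulls in $\HH$ lie on opposite sides of a line, and can only meet along this line. If both images met the line, then by the preceding paragraphs both components would contain the geodesic of $\widetilde X$ with the corresponding endpoints. This is impossible.

\emph{Faces.} The above description shows that each face $R$ of $E$ corresponds to a homeomorphic face $R'$ of $f(E)$ with the same angles. Suppose that $R$ is relatively compact. By the Gauss--Bonnet formula, $R$ and $R'$ have the same hyperbolic area. Since $H_2(Y)=0$, the map $f|_R$ covers $R'$ with degree one. This is impossible, because $f$ multiplies hyperbolic areas by at most $L^2<1$. Finally, $E$ lies in the convex core, since precomposing $f$ with the retraction lowers its local Lipschitz constant in the funnels. So every face contains a funnel.
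\end{proof}

\section{Contraction lines}\label{s:lines}

\subsection{Scaling a convex spine}

A \emph{convex spine} of $Y$ is a finite geodesic graph $G$ each of whose faces is an annulus containing a funnel, with all corner angles at most $\pi$.

Each face is foliated by the geodesic rays perpendicular to its closed geodesic. These rays start transversally from the boundary walk. Let $s$ be arc length on the walk, let $\theta(s)$ be the angle between the walk and the ray, and let $r$ be arc length on the ray. Between the rays issuing from the corners, the metric of $Y$ is
\begin{equation}\label{eq:rays}
g=(dr+\cos\theta\,ds)^2+J^2ds^2,\qquad J_{rr}=J,\quad J>0,\quad J(s,0)=\sin\theta(s).
\end{equation}

For $T\ge1$, let $J_T$ be the solution of $J_{rr}=T^2J$ with the same initial values and derivatives as $J$. Let $g_T$ be the metric obtained by replacing $J$ by $J_T$ in \eqref{eq:rays}. By Sturm's comparison theorem, $J_T$ increases with $T$. So $g_T$ is complete.

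The metric $g_T$ has curvature $-T^2$. The rays and the edges of $G$ remain geodesic, with unchanged lengths and angles, so the pieces glue to a smooth surface. Thus $T^2g_T$ defines a point $Y_T\in\T(S)$. It is characterized by the fact that $G$ is a convex spine of it, with the same angles as in $Y$ and with edge lengths multiplied by $T$. We call $T\mapsto Y_T$ the \emph{contraction line} of $G$. The construction gives the following.

\begin{proposition}\label{p:line}
For $T'\ge T\ge1$, the identity $Y_{T'}\to Y_T$ is a $(T/T')$-Lipschitz homeomorphism. On a given compact set, for $T\le2$, the local Lipschitz constant of the identity $Y\to Y_T$ at a point $y$ is at most
\[
T\bigl(1+c'(T-1)\,d(y,G)^2\bigr),
\]
where $c'$ does not depend on $T$ or $y$.
\end{proposition}

\begin{proof}
The first statement follows from $g_T\le g_{T'}$. For the second, we have $J_T/J=1+O((T-1)r^2)$ on compact sets, and $r=O(d(\cdot,G))$ there by transversality.
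\end{proof}

\begin{example}
Let $X_t$ be the pair of pants whose three boundary components have length $t$. It has a symmetric theta-shaped spine with angles $2\pi/3$. By the trigonometry of trirectangles, its edge length $d(t)$ satisfies
\[
\cosh\frac{d(t)}2=\frac2{\sqrt3}\cosh\frac t4 .
\]
With equal weights this spine is minimizing. So for $t'<t$, Proposition \ref{p:line} gives
\[
L(X_t,X_{t'})=d(t')/d(t),\qquad\text{whereas}\quad K(X_t,X_{t'})=t'/t.
\]
As $t'\to0$, the second quantity tends to $0$ and the first tends to $\log3/d(t)$.
\end{example}

\subsection{Concatenating contraction segments}

Assume again that $L=L(X,Y)<1$, and let $E=E(X,Y)$.

\begin{lemma}\label{l:slack}
There are $c>0$ and an optimal map whose local Lipschitz constant at each point $x$ of the convex core is at most $L(1-c\,d(x,E)^2)$.
\end{lemma}

\begin{proof}
We work with the normalized metric $m$, of curvature $-a^2$. Let $f_0$ be an optimal map with stretch locus $E$ (Theorem \ref{th:GK}). Along each walk of $f_0(E)$, use the coordinates \eqref{eq:rays} given by the perpendiculars to the homotopic closed geodesic. By Theorem \ref{th:A}, the rays with the same initial angles give coordinates near the corresponding walk of $E$, in which $m=g_a$.

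Define a map $k$ near $E$ by $k(s,r)=(s,r-br^3)$. It agrees with $f_0$ on $E$. With $\omega_1=dr+\cos\theta\,ds$ and $\omega_2=\sin\theta\,ds$, we have
\[
m-k^*g=r^2\bigl(6b\,\omega_1^2-6b\cot\theta\,\omega_1\omega_2+(a^2-1)\,\omega_2^2\bigr)+O(r^3).
\]
For small $b>0$, the form in parentheses is uniformly positive definite. So, near $E$, the local Lipschitz constant of $k$ is at most $1-c_1d(x,E)^2$ for some $c_1>0$.

Let $\eta$ be a cutoff function supported in this neighborhood and equal to $1$ near $E$. Let $f(x)$ be the point at the fraction $\varepsilon\eta(x)$ of the geodesic from $f_0(x)$ to $k(x)$. By convexity of the distance, the local Lipschitz constants satisfy
\[
\Lip_xf\le(1-\varepsilon\eta)\Lip_xf_0+\varepsilon\eta\Lip_xk+\varepsilon\,|d\eta|\,d(f_0(x),k(x)).
\]
Near $E$ this is at most $1-\varepsilon c_1d(x,E)^2$. On compact sets disjoint from $E$, the function $\Lip_xf_0$ is bounded away from $1$. So $f$ has the required property for small $\varepsilon$.
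\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Let $E'\subset Y$ be the image of $E$ under the optimal maps. Its faces are locally convex, and each contains a funnel. We can therefore cut them along disjoint geodesic arcs into annuli around the funnels. This extends $E'$ to a convex spine $G$ of $Y$. Let $(Y_T)$ be its contraction line.

Since $L(Y_T,Y)\le1/T$, we have $L(X,Y_T)\ge TL$. Conversely, compose the map $f$ of Lemma \ref{l:slack} with the identity $Y\to Y_T$. We have $d(f(x),G)\le d(x,E)$. By Proposition \ref{p:line}, the composition is $TL$-Lipschitz on the convex core when $T$ is close to $1$. Precomposing with the retraction, we get
\begin{equation}\label{eq:geodesic}
L(X,Y_T)=TL
\end{equation}
for $T$ close to $1$.

By continuity of $L$, there is a largest $T^*\le1/L$ such that \eqref{eq:geodesic} holds on $[1,T^*]$. Suppose that $T^*<1/L$. An optimal map $X\to Y_{T^*}$, followed by the identity $Y_{T^*}\to Y$, is optimal. It follows that $E(X,Y_{T^*})\supset E$, and that optimal maps $X\to Y_{T^*}$ send $E$ into $G$. If the two stretch loci were equal, the preceding argument would apply to $(X,Y_{T^*})$ with the same spine, and \eqref{eq:geodesic} would hold beyond $T^*$. So the inclusion is strict.

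We now start again from $Y_{T^*}$ with a new spine. The successive stretch loci form a strictly increasing chain of geodesic graphs in $X$ without free ends or disk faces. As in Lemma \ref{l:tight}, the length of such a chain is bounded in terms of $S$. After a bounded number of steps we therefore reach a structure $Z$ with $L(X,Z)=1$.

Parametrize the resulting path so that $L(X,Z_s)=s$. For $s'\le s$, Proposition \ref{p:line} provides an $(s'/s)$-Lipschitz homeomorphism $Z_s\to Z_{s'}$. It is optimal because $s'\le s\,L(Z_s,Z_{s'})$.

Finally, suppose that $E$ is a spine. Then $G=E'$, and $Y_{1/L}=X$ by Theorem \ref{th:A}. For $1\le T\le1/L$, Proposition \ref{p:line} gives $L(X,Y_T)\le TL$. So $T^*=1/L$ and $Z_1=X$.
\end{proof}

\end{document}
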